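# Quasi-long-range positional order in a two-dimensional crystal with vacancies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heydenreich, Merkl and Rolles proved that a rotation-invariant planar crystal with hard constraints and random vacancies is orientationally ordered at low temperature. For the same model, we determine the fluctuations of the relative position of two atoms at every distance, uniformly in the volume. We obtain the sharp rate and constant in their theorem, logarithmic growth of the variance, and a two-sided power law for positional correlations. These follow from a theorem on non-convex gradient models with defects, whose interaction need only be measurable away from its minimum. In dimensions $d\ge3$, that theorem gives positional long-range order.

## 1. The model and the main result

### The model

We use the model of [HMR]. Identify $\mathbb C$ with $\mathbb R^2$, and put $\tau=e^{i\pi/3}$, $A_2=\mathbb Z+\tau\mathbb Z$ and $\Lambda=A_2/NA_2$, with $N\ge5$. Let $V$ be $C^2$ near $1$, with $V'(1)=0$ and $V''>0$. Fix a small $\alpha>0$ and $l\in(1-\alpha/2,1+\alpha/2)$.

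A configuration consists of an $NA_2$-periodic set of vacant sites and positions $\omega(x)\in\mathbb R^2$ for the occupied sites, with $\omega(x)-lx$ periodic. Set $\hat\omega=\omega$ at occupied sites. At a vacancy, let $\hat\omega$ be the average of $\omega$ over the six neighbours. Extend $\hat\omega$ affinely to the lattice triangles. The constraints are:

- (Ω1) $|\omega(x)-\omega(y)|\in(1-\alpha,1+\alpha)$ for occupied neighbours $x,y$;
- (Ω2) distinct vacancies are at distance greater than $2$;
- (Ω3) $\hat\omega$ is a bijection of the plane;
- (Ω4) $\hat\omega$ preserves the orientation of every triangle.

The energy is
$$H(\omega)=\sum_{\text{edges }\{x,y\}\text{ with }x,y\text{ occupied}}V(|\omega(x)-\omega(y)|)+m\,\#\{\text{vacancies in }\Lambda\}.$$
The Gibbs measure has density proportional to $e^{-\beta H}$. The reference measure is counting measure on vacancy sets times Lebesgue measure on positions modulo translations.

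As in [HMR], $\alpha$ is small enough that their Corollary 2.4 holds. That is, if $\det F>0$ and $F$ maps a lattice triangle to one with sides $a_j\in(1-\alpha,1+\alpha)$, then
$$\sum_{j=1}^3V(a_j)-3V(l)-\frac{3V'(l)}{2l}(\det F-l^2)\ge c\,\operatorname{dist}(F/l,SO(2))^2. \tag{1}$$

For $x\in\Lambda$, let $|x|$ be the Euclidean distance to $0$ on the torus, and put
$$\xi_x=\hat\omega(x)-\hat\omega(0)-lx .$$
Translation invariance gives $\mathbb E\xi_x=0$.

### Previous results

The main theorem of [HMR], which extends [MR], concerns $|x|=1$. It states that $\mathbb E|\xi_x|^2\to0$ as $\beta\to\infty$, uniformly in $N$ and in $m\ge m_0$. The closest later results are the following.

- Gaál [Ga] proved an analogue for near-lattice hard disks. Aumann [Au] allowed general defects, but with a defect penalty of order $N^2$. These results concern orientation only.
- In three dimensions, orientational order [BCHMR] and positional order [GT] are known in the presence of dislocations, for linearised elasticity.
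- Adams, Buchholz, Kotecký and Müller [ABKM] proved strict convexity of the free energy and a Gaussian scaling limit for non-convex gradient models, including nonlinear elasticity. Hilger [Hi] obtained the decay of gradient covariances. These works require finite, smooth potentials with growth bounds on higher derivatives, have no defect variables, and use tori whose side is a power of a large integer. They do not cover the present model. See [BCS] for recent work and further references on non-convex gradient models.
- Conlon and Spencer [CS] controlled the generating function of height differences for a class of convex scalar potentials. Richthammer [Ri] proved a logarithmic lower bound on displacements of hard disks.

### The main result

Put $a_\parallel=V''(l)$ and $a_\perp=V'(l)/l$. The Hessian of $H$ at the perfect lattice is
$$\langle u,\mathcal Au\rangle=\sum_{y\in\Lambda}\sum_{z\in\{1,\tau,\tau^2\}}\Big(a_\parallel\big(z\cdot(u(y+z)-u(y))\big)^2+a_\perp\big(z^\perp\cdot(u(y+z)-u(y))\big)^2\Big).$$
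Let $G_N(x)$ be the covariance matrix of $u(x)-u(0)$ under the Gaussian weight $e^{-\langle u,\mathcal Au\rangle/2}$. Set
$$\kappa_0=\frac{2}{\sqrt3\,\pi}\Big(\frac1{3a_\parallel+a_\perp}+\frac1{a_\parallel+3a_\perp}\Big).$$
All scalar products are extended bilinearly to complex vectors.

**Theorem 1.** There are $m_0,t_0,C>0$ such that for every $\varepsilon>0$ there is $\beta_0$ with the following property. For all $\beta\ge\beta_0$, $m\ge m_0$ and $N\ge5$ there is $\kappa=\kappa(\beta,m,N)$ with $|\kappa-\kappa_0|\le\varepsilon$ such that, for every $x\in\Lambda\setminus\{0\}$:

**(a)** We have
$$(1-\varepsilon)G_N(x)\le\beta\,\mathbb E[\xi_x\xi_x^T]\le(1+\varepsilon)G_N(x),\qquad \big|\beta\,\mathbb E[\xi_x\xi_x^T]-\kappa\log|x|\,I\big|\le C.$$

**(b)** For $t\in\mathbb C^2$ with $|t|\le t_0$,
$$\mathbb E\,e^{\sqrt\beta\,t\cdot\xi_x}=|x|^{\kappa\,t\cdot t/2}\,e^{R},\qquad |R|\le C|t|^2.$$

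**(c)** For $\mathbf k\in\mathbb R^2$ with $|\mathbf k|\le t_0\sqrt\beta$, and with $\eta=\kappa|\mathbf k|^2/(2\beta)$,
$$\mathbb E\big[e^{i\mathbf k\cdot\xi_x}1_{\{0,x\text{ occupied}\}}\big]=|x|^{-\eta}e^{R'},\qquad|R'|\le\varepsilon+C|\mathbf k|^2/\beta.$$

The case $|x|=1$ of (a) contains the main theorem of [HMR], with the exact rate $1/\beta$ and the exact constant. By (b), at fixed large $\beta$ the vector $\xi_x/\sqrt{\kappa\beta^{-1}\log|x|}$ tends to a standard Gaussian as $|x|\to\infty$.

Fix a reciprocal vector $\mathbf k\neq0$ of $lA_2$ and take $\beta$ large. Summing (c) over $x$ gives, uniformly in $N$,
$$N^{-2}\,\mathbb E\Big|\sum_{x\in\Lambda\text{ occupied}}e^{i\mathbf k\cdot\omega(x)}\Big|^2\asymp N^{2-\eta}.$$
These are the algebraic Bragg peaks predicted for two-dimensional solids [NH].

As in [HMR], the model has no dislocations. We do not prove that $\kappa$ converges as $N\to\infty$, but all the estimates pass to subsequential infinite-volume limits.

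## 2. A general theorem

Let $d\ge2$, $N\ge2$, $\Lambda=(\mathbb Z/N\mathbb Z)^d$ and $\square=\{-r,\dots,r\}^d$ with $r\ge1$. A configuration is a field $u:\Lambda\to\mathbb R^n$ modulo constants, together with labels $\sigma_x$ in a finite set $\mathcal S\ni0$. Nonzero labels represent defects. Write
$$Du(x)=(u(x+a)-u(x))_{a\in\square},\qquad\sigma^x=(\sigma_{x+a})_{a\in\square},$$
and let $\nabla$ denote forward differences.

The Gibbs weight is $\exp(-\beta\sum_xU(Du(x),\sigma^x))$. Here $U$ is measurable, takes values in $[0,\infty]$, and satisfies:

- (H1) $U(z,\sigma)\ge c_0\big(\sum_{i=1}^d|z_{e_i}|^2+1_{\{\sigma_0\ne0\}}\big)$ for some $c_0>0$;
- (H2) $U(z,0)=\frac12Q(z)+o(|z|^2)$ as $z\to0$, for a quadratic form $Q$.

For a small real quadratic form $q$ on $\mathbb R^{n\times d}$, define the symmetric operator $\mathcal A_q$ by
$$\langle u,\mathcal A_qu\rangle=\sum_x\big[Q(Du(x))+q(\nabla u(x))\big].$$
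Its inverse is taken on fields of mean zero.

**Theorem 2.** Fix $n_0\ge2$. There is $t_0\in(0,1]$ such that for every $\varepsilon>0$ there is $\beta_0$ with the following property. For all $\beta\ge\beta_0$ and all $N$ there is $q$ with $|q|\le\varepsilon$ such that
$$\Big|\,e^{-\frac12\langle g,\mathcal A_q^{-1}g\rangle}\,\mathbb E\Big[e^{\sqrt\beta\langle g,u\rangle}\prod_{y\in O}\chi(\sigma_y)\Big]-1\Big|\le\varepsilon. \tag{2}$$
This holds simultaneously for:

- all $O\subset\Lambda$ with $|O|\le n_0$;
- all $g:\Lambda\to\mathbb C^n$ supported in $O$, with $\sum g=0$ and $\max|g|\le t_0$;
- all $\chi:\mathcal S\to\mathbb C$ with $\chi(0)=1$ and $|\chi|\le2$.

The constants $t_0,\beta_0$ depend on $U$ only through $d,n,r,|\mathcal S|,c_0$ and $U(\cdot,0)$.

The error in (2) is multiplicative, so the estimate remains sharp when the expectation is polynomially small in the distance.

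**Sources of the method.** The proof is a self-contained renormalisation group argument in the tradition of Brydges and Yau [BY]. The large-field weights are a variational version of those in [ABKM]. The polynomial covariance decomposition follows the idea of [Ba]. Preliminary smoothing by independent noise is used in [BPR], and a separate flow for observables in [Hi]. The use of a null Lagrangian to remove rotational degeneracy comes from [FT, CDKM] and is also used in [ABKM]. Our polymers are not tied to a block grid, which preserves translation invariance for every $N$.

## 3. Proof of Theorem 2

We will choose a large integer $L$. Constants $c,C$ do not depend on $L$, while $C_L$ may. No constant depends on $N$, $\beta$, the scale, or the small form $q$. Distances in this section are $\ell^\infty$ distances.

### 3.1 Reduction to a small perturbation

From $U(Du(x),\sigma^x)$ subtract $\frac{c_0}2|\nabla_iu(x)|^2$, and add the average of the same quantity over the edges of direction $i$ in $x+\square$. Do this for each $i$. In the same way, spread $\frac{c_0}21_{\{\sigma_x\ne0\}}$ over $x+\square$.

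Neither the total energy nor $\mathcal A_q$ changes. We may therefore assume that $Q$ is positive definite and that
$$U(z,\sigma)\ge c_1\big(Q(z)+1_{\{\sigma\ne0\}}\big),\qquad 0<c_1<\tfrac12.$$

Put $\varphi=\sqrt\beta\,u$ and
$$w(z,\sigma)=e^{Q(z)/2-\beta U(z/\sqrt\beta,\sigma)}-1_{\{\sigma=0\}}.$$
For $\sigma\ne0$ we have $|w|\le e^{-c_1\beta}e^{(1-2c_1)Q/2}$. For $\sigma=0$ we have $|w|\le1+e^{(1-2c_1)Q/2}$, and $w\to0$ locally uniformly by (H2). Hence
$$\varepsilon_\beta:=\sup|w|e^{-(1-c_1)Q/2}\longrightarrow0\qquad(\beta\to\infty),$$
with the uniformity stated in the theorem.

Fix $\theta=1-c_1/2<\theta_1<\theta_2<1$. Put $\nu=1/\theta_2>1$, let $\nu'$ be the conjugate exponent, and set $\|w\|_*=\sup|w|e^{-\theta Q/2}$.

### 3.2 Decomposition of the covariance

The operator $\mathcal A_q$ has range at most $2r$. Its Hermitian symbol lies between $c|p|^2$ and $C|p|^2$ for $p\in[-\pi,\pi]^d$. Fix $\gamma>0$ with $\gamma\mathcal A_q\le1$ for all small $q$.

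The Fejér polynomial $F_j$, of degree $j-1$, is defined by $F_j(\sin^2\vartheta)=\sin^2(j\vartheta)/(j\sin\vartheta)^2$. On $[0,1]$ it satisfies
$$0\le F_{jL}(\lambda)\le F_j(\lambda)\le\min\{1,(j^2\lambda)^{-1}\},\qquad1-F_j(\lambda)\le2j^2\lambda. \tag{3}$$
These follow from $|\sin jt|\le j|\sin t|$ and $F_j(\sin^2\vartheta)=j^{-2}\sum_{a,b=1}^j\cos2(a-b)\vartheta$.

Set $L_k=L^k$, $r_1=6dr$ and $\rho=10r_1$. Let $k_*$ be the largest $k\ge0$ with $10\rho L_k\le N$, or $0$ if there is none. Thus $N\le10\rho L\,L_{k_*}$. With $P_k=F_{L_k}(\gamma\mathcal A_q)^{3d}$, define
$$\Gamma_{-1}=\gamma I,\qquad\Gamma_k=\mathcal A_q^{-1}(1-\gamma\mathcal A_q)(P_k-P_{k+1})\quad(0\le k<k_*),$$
$$\Gamma_{k_*}=\mathcal A_q^{-1}(1-\gamma\mathcal A_q)P_{k_*}.$$
For $k<k_*$ we read $\Gamma_k$ as a polynomial in $\mathcal A_q$, acting on all fields. It has range at most $r_1L_{k+1}$. We let $\Gamma_{k_*}$ vanish on constants.

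All $\Gamma_k$ are positive semidefinite, and their sum is $\mathcal A_q^{-1}$ on fields of mean zero. By (3), for $k\ge0$ and nonzero torus momenta $p$,
$$\sum_{i\ge k}\hat\Gamma_i(p)\le C|p|^{-2}(1+L_k|p|)^{-6d},\qquad\hat\Gamma_k(p)\le CL_{k+1}^2. \tag{4}$$
For $k=k_*$, the second bound uses $|p|\ge2\pi/N$.

Let $\zeta_k$ be independent centred Gaussian fields with covariances $\Gamma_k$, and put
$$E_k^gF=E\big[F(\zeta_k)\,e^{\langle g,\zeta_k\rangle-\frac12\langle g,\Gamma_kg\rangle}\big].$$
Summing (4) over $p$ gives $E|\langle g,\zeta_k\rangle|^2\le C_Lt_0^2L_k^{2-d}\le C_Lt_0^2$. The last bound also holds for $k=-1$. Choose $t_0=t_0(L)$ so small that the exponential density has $L^{2\nu'}$ norm at most $2$. In particular,
$$|E_k^gF|\le2\|F(\zeta_k)\|_\nu. \tag{5}$$

For $k<k_*$, the functional $E_k^g$ factorises over functions that depend on sets separated by more than the range of $\Gamma_k$. For real $g$ this holds because only the mean of the Gaussian changes. For complex $g$ it follows by analytic continuation. Similarly, $E_k^g=E_k^0$ on functions that depend on a set beyond that range from $O$.

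### 3.3 Weights and norms

Let $h_k=2^kh$, where $h$ is a large constant. For $X\subset\Lambda$ and $k\ge0$, put $|X|_k=L_k^{-d}|X|$, with $|X|_{-1}=|X|$, and
$$|\varphi|_{k,X}=h_k^{-1}\max_{x\in X}\max_{1\le|\mu|\le d+1}L_k^{d/2+|\mu|-1}|\nabla^\mu\varphi(x)|,$$
$$W_k(X,\varphi)=\sum_{1\le|\mu|\le2d+1}L_k^{2|\mu|-2}\sum_x|\nabla^\mu\varphi(x)|^2.$$
The last sum includes only those $x$ for which all sites entering $\nabla^\mu\varphi(x)$ lie in $X$. Clearly
$$|\varphi|_{k,X}\le2L^{-d/2}|\varphi|_{k+1,X}. \tag{6}$$

If $b$ is a box with sides between $L_k$ and $5L_k$, and $b^+$ is its $(2d+1)$-neighbourhood, then
$$|\varphi|_{k,b}^2\le Ch_k^{-2}W_k(b^+,\varphi). \tag{7}$$
To see this, apply in each coordinate the inequality $\max|f|^2\le\frac2j\sum|f|^2+2j\sum|\nabla f|^2$, valid on an interval of $j$ sites.

Define the large-field weights recursively, for $-1\le k<k_*$:
$$R_{-1}(X,\varphi)=\frac\theta2\sum_{x:\,x+\square\subset X}Q(D\varphi(x)),$$
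$$R_k^+(X,\varphi)=\sup_f\Big[R_k(X,\varphi+\Gamma_kf)-\frac{\theta_2}2\langle f,\Gamma_kf\rangle\Big],\qquad R_{k+1}=R_k^++h_{k+1}^{-2}W_{k+1}.$$
The supremum is over real $f$ such that the $r_1L_{k+1}$-neighbourhood of $\operatorname{supp}f$ lies in $X$. Call such $f$ admissible.

**Lemma 1.** If $h$ is large and $q$ is small, both independently of $L$, then the following hold.

1. $R_k(X,\cdot)$ and $R_k^+(X,\cdot)$ are nonnegative quadratic forms in $\varphi|_X$. They are superadditive over disjoint sets, and hence increasing in $X$. For $k\ge0$, $R_k\le CW_k$.
2. There is a constant $C_1\ge1$ such that, if $k<k_*$ and $Y$ contains the $r_1L_{k+1}$-neighbourhood of $X$, then
$$\|e^{R_k(X,\varphi+\zeta_k)}\|_\nu\le C_1^{|X|_k}e^{R_k^+(Y,\varphi)}. \tag{8}$$
Moreover, $\|e^{R_{k_*}(\Lambda,\zeta_{k_*})}\|_\nu\le C_L$.

*Proof.* For arbitrary real $f=(f_{-1},\dots,f_k)$, put $\|f\|^2=\sum_i\langle f_i,\Gamma_if_i\rangle$ and $v_j=\sum_{j\le i\le k}\Gamma_if_i$. Define
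$$\mathcal Q(\varphi,f)=R_{-1}(X,\varphi+v_{-1})+\sum_{j=0}^kh_j^{-2}W_j(X,\varphi+v_j).$$
Cauchy–Schwarz at each momentum, together with (4), gives $\langle v_{-1},\mathcal A_qv_{-1}\rangle\le\|f\|^2$ and $W_j(\Lambda,v_j)\le C\|f\|^2$. Hence
$$\mathcal Q(0,f)\le\tfrac12(\theta+C|q|+Ch^{-2})\|f\|^2\le\tfrac{\theta_1}2\|f\|^2. \tag{9}$$

Unrolling the recursion shows that $R_k(X,\varphi)$ is the supremum of $\mathcal Q(\varphi,f)-\frac{\theta_2}2\|f\|^2$ over admissible $f_{-1},\dots,f_{k-1}$, with $f_k=0$. Since
$$\mathcal Q(\varphi,f)\le(\theta_2/\theta_1)\mathcal Q(0,f)+C\mathcal Q(\varphi,0),$$
we get $R_k\le C\mathcal Q(\varphi,0)\le CW_k$ for $k\ge0$. A finite partial supremum of a quadratic form is a quadratic form, and the choice $f=0$ gives nonnegativity.

Suppose $f,f'$ are admissible for disjoint sets $X,X'$. Then $\Gamma_kf$ vanishes outside $X$, $\Gamma_kf'$ vanishes outside $X'$, and $\langle f,\Gamma_kf'\rangle=0$. Testing with $f+f'$ proves superadditivity by induction.

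Using (9) with arbitrary $f_k$ gives $R_k(X,\Gamma_kf_k)\le\frac{\theta_1}2\langle f_k,\Gamma_kf_k\rangle$. Define a symmetric matrix $T$ by $\frac12\langle v,Tv\rangle=\nu R_k(X,\Gamma_k^{1/2}v)$. Then $0\le T\le\theta_1/\theta_2$. By part 1 and (4), or directly if $k=-1$,
$$\operatorname{tr}T=2\nu\,ER_k(X,\zeta_k)\le C|X|_k.$$
Gaussian integration gives
$$Ee^{\nu R_k(X,\varphi+\zeta_k)}=\det(1-T)^{-1/2}\exp\sup_v\big[\nu R_k(X,\varphi+\Gamma_k^{1/2}v)-\tfrac12|v|^2\big].$$
The determinant factor is at most $e^{C|X|_k}$.

In the supremum we may take $v=\Gamma_k^{1/2}f$ with $\operatorname{supp}f\subset X$, because vectors orthogonal to these do not change $\Gamma_k^{1/2}v$ on $X$. Such $f$ are admissible for $Y$, which proves (8). The last assertion is the same calculation at $\varphi=0$, using $|\Lambda|_{k_*}\le C_L$. ∎

Fix $h$, and fix $A=4C_1$. For a complex-valued $C^3$ function $F$ of real fields, put
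$$|F|_{k,X,\varphi}=\sum_{j=0}^3\frac1{j!}\sup_{|\psi_i|_{k,X}\le1}|F^{(j)}(\varphi)(\psi_1,\dots,\psi_j)|.$$
This is submultiplicative. By (6), $|F|_{k+1,Y,\varphi}\le|F|_{k,X,\varphi}$ when $X\subset Y$.

Let $B_k(y)$ be the cube of radius $\rho L_k$ centred at $y\in\Lambda$. A *$k$-polymer* is a nonempty connected union of such cubes. An *activity* $K$ assigns to each $k$-polymer $X$ a $C^3$ function $K(X,\varphi)$ of $\varphi|_X$ modulo constants. Define
$$\|K(X)\|=\sup_\varphi|K(X)|_{k,X,\varphi}\,e^{-R_k(X,\varphi)},\qquad\|K\|=\max_x\sum_{X\ni x}A^{|X|_k}\|K(X)\|,$$
$$\Xi(K)(\varphi)=\sum_{\{X_i\}\text{ pairwise disjoint}}\ \prod_iK(X_i,\varphi).$$
The empty family contributes $1$. The norm of an activity is always taken at its own scale.

For a quadratic form $q'$ on $\mathbb R^{n\times d}$, let
$$\mathcal M_k(q')(X,\varphi)=\sum_{y:\,B_k(y)=X}\tfrac12q'(\nabla\varphi(y)).$$
By (7), or directly if $k=0$, each term has norm at most $Ch_k^2L_k^{-d}|q'|$. Hence
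$$\|\mathcal M_k(q')\|\le Ch_k^2|q'|. \tag{10}$$

### 3.4 The first integration

This step sums over the defects and removes all discontinuities.

**Lemma 2.** Let $w_x$, $x\in\Lambda$, be measurable with $\|w_x\|_*\le\delta$, where $\delta$ is small. Put
$$F(\varphi)=\sum_\sigma\prod_x\big(1_{\{\sigma^x=0\}}+w_x(D\varphi(x),\sigma^x)\big).$$
Then $E_{-1}^gF(\varphi+\zeta_{-1})=\Xi(K_0)(\varphi)$ for an activity with $\|K_0\|\le C\delta$. Up to an activity of norm at most $C\delta^2$, $K_0$ equals
$$X\longmapsto\sum_{x:\,B_0(x)=X}E_{-1}^g\,w_x(D\varphi(x)+D\zeta_{-1}(x),0). \tag{11}$$
The activity (11) has norm at most $C\max_x\|w_x\|_*$.

*Proof.* Expanding the product gives $F=\sum_{P\subset\Lambda}F_P$. Here $F_P$ is the sum of $\prod_{x\in P}w_x$ over those $\sigma$ for which $\sigma_y=0$ unless $y+\square\subset P$.

Split $P$ into clusters by joining $x$ and $x'$ when $B_0(x)\cap B_0(x')\ne\emptyset$. Both $F_P$ and its $E_{-1}^g$-expectation factorise over the clusters. The identity therefore holds if $K_0(X,\varphi)$ is the sum of $E_{-1}^gF_P(\varphi+\zeta_{-1})$ over single clusters $P$ with $\bigcup_{x\in P}B_0(x)=X$.

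For such $P$ we have $|X|\le C|P|$ and
$$|F_P(\varphi)|\le(|\mathcal S|\delta)^{|P|}e^{R_{-1}(P+\square,\varphi)}.$$
To differentiate in a direction $\psi$ with $|\psi|_{0,X}\le1$, subtract its value at one point of $X$, and then set it to zero outside $X$. This gives $\|\psi\|_2\le C|X|^{3/2}$. Now use
$$E_{-1}^gF_P(\varphi+\psi+\zeta)=E_{-1}^g\big[F_P(\varphi+\zeta)\,e^{\langle\psi,\zeta\rangle/\gamma-\langle g,\psi\rangle-\|\psi\|_2^2/(2\gamma)}\big].$$
Up to three derivatives of the exponential at $\psi=0$ produce factors whose $L^{2\nu'}$ norms are polynomially bounded in $|X|$. By Hölder's inequality and (8), the contribution of $P$ has norm at most $(C\delta)^{|P|}$, including the factor $A^{|X|}$.

At most $C^j$ clusters of size $j$ have a polymer containing a given site. Summing over $j$ proves the bounds. The clusters of size one give (11). ∎

### 3.5 The general step

Fix $0\le k<k_*$, and write $\ell=L_k$ and $\ell'=L_{k+1}$. Every $k$-polymer $X$ satisfies
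$$\operatorname{diam}X\le C\ell|X|_k,\qquad X\text{ is covered by at most }C(1+|X|_k/L)\text{ cubes of radius }\ell'. \tag{12}$$
Indeed, a maximal disjoint family of its constituent cubes has at most $|X|_k$ members, and their threefold dilates cover $X$. Since $X$ is connected, a walk of length at most $C\ell|X|_k$ visits all their centres.

Call $X$ *small* if $\operatorname{diam}X\le\ell'$, and *large* otherwise. A *rooted polymer* is a pair $(X,y)$ with $y\in X$. Its *hull* is $B_{k+1}(y)$ if $X$ is small, and $\bigcup_{x\in X}B_{k+1}(x)$ if $X$ is large. In either case the hull contains the $r_1\ell'$-neighbourhood of $X$. The hull of a point $y$ is $B_{k+1}(y)$.

A *counterterm* is a family $J=(J_y)_{y\in\Lambda}$, where $J_y$ is an affine function of $(\nabla^\mu\varphi(y))_{1\le|\mu|\le d+1}$. Its norm is
$$\|J\|=\ell'^d\max_y|J_y|_{k+1,\{y\},0}.$$

A *cluster* now consists of a set $P$ of points and a set of rooted polymers $(X_i,y_i)$ with pairwise disjoint $X_i$. We require that it is nonempty and that the intersection graph of its hulls is connected. Define the $(k+1)$-activity
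$$\mathcal R^g(K,J)(Y,\varphi)=\sum_{\substack{\text{clusters whose}\\\text{hulls have union }Y}}\ \prod_{y\in P}(e^{-J_y(\varphi)}-1)\;E_k^g\prod_i\frac{K(X_i,\varphi+\zeta_k)}{|X_i|}.$$
Then
$$E_k^g\,\Xi(K)(\varphi+\zeta_k)=e^{\sum_yJ_y(\varphi)}\,\Xi(\mathcal R^g(K,J))(\varphi). \tag{13}$$
To verify this, multiply the left side by $\prod_y(1+(e^{-J_y}-1))$, expand, and average over the root of each polymer. Group the points and rooted polymers into maximal clusters. Polymers in different clusters are separated by more than the range of $\Gamma_k$, so the expectation factorises.

The linear part of $\mathcal R^g$ is
$$\mathcal L^g(K,J)(Y,\varphi)=\sum_{(X,y)\text{ with hull }Y}\frac{E_k^gK(X,\varphi+\zeta_k)}{|X|}-\sum_{y:\,B_{k+1}(y)=Y}J_y(\varphi).$$

**Lemma 3.** Let $L$ be large, and put $s=\|K\|+\|J\|$. Then $\|\mathcal L^g(K,J)\|\le C_Ls$. If $s$ is small enough, depending on $L$, then
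$$\|\mathcal R^g(K,J)-\mathcal L^g(K,J)\|\le C_Ls^2.$$

*Proof.* We show that $\|\mathcal R^g(K,J)\|\le2$ whenever $s\le\delta_L$, for some $\delta_L\in(0,1]$. Both claims then follow from Cauchy's formula for $z\mapsto\mathcal R^g(zK,zJ)$.

Partition $\Lambda$ into a product grid of boxes with sides between $\ell'$ and $2\ell'$, called cells. They serve only in this estimate. Consider a cluster whose hulls have union $Y$. By (5), superadditivity and (8),
$$\Big|E_k^g\prod_iK(X_i,\cdot+\zeta_k)\Big|_{k+1,Y,\varphi}\le2e^{R_k^+(Y,\varphi)}\prod_iC_1^{|X_i|_k}\|K(X_i)\|. \tag{14}$$

For each cell $b$ meeting $P$, put $n_b=|P\cap b|$ and $s_b=|\varphi|_{k+1,b}$. The sets $b^+$ lie in $Y$ and have bounded overlap. Thus (7) gives
$$\sum_bs_b^2\le C_2h_{k+1}^{-2}W_{k+1}(Y,\varphi).$$
Since $1\le n_b\le(2\ell')^d$,
$$\prod_{y\in P\cap b}|e^{-J_y}-1|_{k+1,Y,\varphi}\le\big(\|J\|\ell'^{-d}(1+s_b)\big)^{n_b}e^{2^d(1+s_b)}\le(C\|J\|\ell'^{-d})^{n_b}\sqrt{n_b!}\;e^{s_b^2/C_2}.$$
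The field-dependent factors here and in (14) multiply to at most $e^{R_{k+1}(Y,\varphi)}$.

It remains to sum over clusters. Let $\mathcal B$ be the set of cells meeting $Y$, and let $j=|\mathcal B|$. This set is connected, and at most $C_3^j$ such sets contain a given cell. We have $|Y|_{k+1}\le2^dj$, and (12) gives $j\le C|P|+C\sum_i(1+|X_i|_k/L)$. For large $L$ it follows that
$$A^{|Y|_{k+1}}\le(4C_3)^{-j}\,C^{|P|}\prod_i\big(C\,2^{|X_i|_k}\big). \tag{15}$$

Fix $\mathcal B$. Sum over all point sets and all sets of rooted polymers whose points and roots lie in its cells, dropping the other constraints. Since $|X|\ge\ell^d$ and $A\ge2C_1$, the result is at most
$$2(4C_3)^{-j}\Big(\sum_{a\ge0}\frac{(C\|J\|)^a}{\sqrt{a!}}\Big)^j\exp\big(CL^dj\|K\|\big).$$
For small $\delta_L$ this is at most $2(2C_3)^{-j}$. Summing over $\mathcal B$ gives the bound $2$. ∎

### 3.6 Contraction

**Lemma 4.** Let $L$ be large.

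**(i)** To each real translation-invariant activity $K$ one can assign, linearly, a real quadratic form $\bar q(K)$ and a real counterterm $J(K)$ whose coefficients do not depend on $y$. They satisfy $\bar q(\mathcal M_k(q'))=q'$ and
$$|\bar q(K)|\le C_4h_k^{-2}\|K\|,\qquad\|J(K)\|\le C_L\|K\|,$$
$$\|\mathcal L^0(K,J(K))-\mathcal M_{k+1}(\bar q(K))\|\le CL^{-1}\|K\|.$$

**(ii)** Suppose instead that $K$ vanishes on polymers disjoint from $O$. Then there is a counterterm $e(K)$, consisting of constants $e_y$ that vanish unless $B_{k+1}(y)$ meets $O$, such that
$$\|e(K)\|+\sum_y|e_y|\le C_L\|K\|,\qquad\|\mathcal L^g(K,e(K))\|\le CL^{-1}\|K\|.$$

In (i), the sum $\sum_yJ(K)_y(\varphi)$ is independent of $\varphi$, because differences sum to zero on the torus.

*Proof.* Put $F_X=E_k^gK(X,\cdot+\zeta_k)$, with $g=0$ in (i). For any hull $Y$ of $X$, (5) and (8) give
$$|F_X|_{k,X,\varphi}\le M_Xe^{R_k^+(Y,\varphi)},\qquad M_X=2C_1^{|X|_k}\|K(X)\|. \tag{16}$$

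*Large polymers.* These have $|X|_k\ge cL$ by (12). By (15) and $A=4C_1$,
$$A^{|Y|_{k+1}}M_X\le C2^{-cL}A^{|X|_k}\|K(X)\|.$$
If $Y$ contains a given site $x$, then one of the cubes forming $X$ meets $B_{k+1}(x)$. So $X$ contains one of $CL^d$ sites that depend only on $x$. In both (i) and (ii), large polymers therefore contribute at most $CL^d2^{-cL}\|K\|\le CL^{-1}\|K\|$.

*Small polymers in (i).* Fix $(X,y)$ and its hull $Y=B_{k+1}(y)$. Let $b$ be the cube of radius $2\ell'$ around $y$. Let $T_{X,j}$ be the homogeneous Taylor term of degree $j$ of $F_X$ at $0$.

The cube $Y$ does not wrap around the torus. On it define the Newton polynomials
$$\pi_y^j\psi(x)=\sum_{1\le|\mu|\le j}\binom{x-y}{\mu}\nabla^\mu\psi(y),\qquad j\in\{1,d\}.$$
The differences of $\psi-\pi_y^j\psi$ of orders $1,\dots,j$ vanish at $y$. Its higher differences equal those of $\psi$. Summing along lattice paths from $y$ and using (12), we obtain
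$$|\pi_y^j\psi|_{k,X}\le CL^{-d/2}|\psi|_{k+1,\{y\}},\qquad|\psi-\pi_y^j\psi|_{k,X}\le CL^{-d/2-j}|X|_k^j\,|\psi|_{k+1,b}. \tag{17}$$

Define
$$J(K)_y(\varphi)=\sum_{\text{small }X\ni y}\frac{T_{X,0}+T_{X,1}(\pi_y^d\varphi)}{|X|},\qquad\tfrac12\bar q(K)(\nabla\varphi(y))=\sum_{\text{small }X\ni y}\frac{T_{X,2}(\pi_y^1\varphi)}{|X|}.$$
Translation invariance makes the coefficients independent of $y$. The bounds on $J$ and $\bar q$ follow from (16), (17) and the two estimates
$$|\pi_y^1\varphi|_{k,X}\le h_k^{-1}\ell^{d/2}|\nabla\varphi(y)|,\qquad\sum_{X\ni y}\frac{|X|_k^dM_X}{|X|}\le C\ell^{-d}\|K\|. \tag{18}$$

Now let $K=\mathcal M_k(q')$. For $L\ge2\rho$, the cubes $B_k(\cdot)$ are small. Exactly $|B_k(0)|$ of them contain $y$, and each has $T_{X,2}(\pi_y^1\varphi)=\frac12q'(\nabla\varphi(y))$. Hence $\bar q(K)=q'$.

For general $K$, the remainder attached to $(X,y)$ is
$$G_{X,y}=\Big(F_X-\sum_{j=0}^2T_{X,j}\Big)+\big(T_{X,1}-T_{X,1}\circ\pi_y^d\big)+\big(T_{X,2}-T_{X,2}\circ\pi_y^1\big).$$
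The first bracket vanishes to second order at $0$ and has the same third derivative as $F_X$. Apply Taylor's formula along $t\varphi$, $0\le t\le1$, to it and to its derivatives. By (6), (16) and $R_k^+(Y,t\varphi)\le R_k^+(Y,\varphi)$, this gains a factor $L^{-3d/2}$.

By (17), the second bracket gains $L^{-3d/2}|X|_k^d$, and the third gains $L^{-d-1}|X|_k$. Since $3d/2\ge d+1$,
$$|G_{X,y}|_{k+1,Y,\varphi}\le CL^{-d-1}|X|_k^dM_X\,(1+|\varphi|_{k+1,b})^3e^{R_k^+(Y,\varphi)}.$$
By (7), the last two factors together are at most $Ce^{R_{k+1}(Y,\varphi)}$. Also $A^{|Y|_{k+1}}\le C$, and at most $C\ell'^d$ roots $y$ have $B_{k+1}(y)$ containing a given site. By (18), the total contribution is at most $CL^dL^{-d-1}\|K\|$.

*Small polymers in (ii).* Put $e_y=\sum_{\text{small }X\ni y}F_X(0)/|X|$. The support property is immediate. The bounds on $e$ follow from $\sum_XM_X\le2n_0\|K\|$. The same Taylor argument, now at order zero, gives
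$$|F_X-F_X(0)|_{k+1,Y,\varphi}\le CL^{-d/2}M_Xe^{R_{k+1}(Y,\varphi)}.$$
Sum over all $X$ and use $d\ge2$. ∎

### 3.7 Choice of the quadratic form

Regard $q$ as a function of $z=D\varphi(x)$ through the components $z_{e_i}$. Put $c_q=\frac12Eq(\nabla\zeta_{-1}(0))$ and
$$w^q=(1_{\{\sigma=0\}}+w)\,e^{q/2-c_q}-1_{\{\sigma=0\}}.$$
For every $q$, the Gibbs density of $(\varphi,\sigma)$ is proportional to
$$e^{-\frac12\langle\varphi,\mathcal A_q\varphi\rangle}\prod_x\big(1_{\{\sigma^x=0\}}+w^q(D\varphi(x),\sigma^x)\big). \tag{19}$$

For small $q$,
$$\|w^q-1_{\{\sigma=0\}}(q/2-c_q)\|_*\le C(\varepsilon_\beta+|q|^2).$$
Let $K_0$ be the activity of Lemma 2 for $w_x=w^q$ and $g=0$. It is real and translation invariant. By (11) and the choice of $c_q$,
$$\|K_0-\mathcal M_0(q)\|\le C(\varepsilon_\beta+|q|^2). \tag{20}$$

Let $\delta>0$ be small, depending on $L$, and let $\beta$ be so large that $\varepsilon_\beta\le\delta^2$. Consider the finite-dimensional compact convex set
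$$\mathcal K=\{(q_k)_{0\le k\le k_*}:\ h_k^2|q_k|\le2C_4\delta\,2^{-k}\}.$$
Given a sequence in $\mathcal K$, use $q=q_0$ in the covariances, in the norms and in $K_0$. Put $S_0=K_0-\mathcal M_0(q_0)$ and, recursively,
$$K_k=\mathcal M_k(q_k)+S_k,\qquad S_{k+1}=\mathcal R^0(K_k,J(K_k))-\mathcal M_{k+1}(\bar q(K_k)).$$
All these activities are real and translation invariant. We claim that
$$\|S_k\|\le\delta2^{-k},\qquad\|K_k\|\le C\delta2^{-k}. \tag{21}$$
By (10), the second bound follows from the first. The first holds for $k=0$ by (20). If it holds at $k$, Lemmas 3 and 4 give
$$\|S_{k+1}\|\le(CL^{-1}+C_L\delta)\,\delta2^{-k}.$$
Fix $L$ so that the factors $CL^{-1}$ here and in Lemma 4(ii) are at most $1/8$. Then (21) follows for all small $\delta$. This choice of $L$ also fixes $t_0$.

Define
$$q_k'=-\sum_{j=k}^{k_*-1}\bar q(S_j).$$
By Lemma 4 and (21), the map $(q_k)\mapsto(q_k')$ sends $\mathcal K$ into itself.

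This map is continuous. Indeed, each $K_k(X,\varphi)$ and its first three derivatives are jointly continuous in $\varphi$ and the sequence. For $k=0$ this follows by dominated convergence from the formula in the proof of Lemma 2. For the induction step, write $\zeta_k=\Gamma_k^{1/2}v$ with $v$ standard Gaussian. The integrands are then pointwise continuous in the parameters. By Lemma 1 they are locally uniformly bounded in $L^\nu$, and so uniformly integrable. The same bound justifies differentiation under the expectations.

Brouwer's theorem gives a fixed point. At it, $q_{k+1}=q_k+\bar q(S_k)=\bar q(K_k)$. We have thus found $q=q_0$ with $|q|\le C\delta$, and activities satisfying (21), such that
$$K_{k+1}=\mathcal R^0(K_k,J(K_k)). \tag{22}$$
This choice of $q$ does not depend on $O$, $g$ or $\chi$.

### 3.8 Inserting the observable

Since $\chi(0)=1$, inserting $\prod_{y\in O}\chi(\sigma_y)$ in (19) replaces $w^q$ by $\chi(\sigma_y)w^q$ at each $y\in O$. Let $\tilde K_0$ be the activity of Lemma 2 for these factors and the source $g$. Define recursively
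$$D_k=\tilde K_k-K_k,\qquad\tilde K_{k+1}=\mathcal R^g\big(\tilde K_k,\,J(K_k)+e(D_k)\big).$$

The activity $D_k$ vanishes on polymers disjoint from $O$, so Lemma 4(ii) applies to it. For $k=0$ this is clear from the construction. For the induction step, consider a cluster whose hulls avoid $O$. Its polymers have $\tilde K_k=K_k$, its points have $e_y=0$, and $E_k^g$ acts on it as $E_k^0$. So its contributions to $\tilde K_{k+1}$ and to (22) agree.

Lemma 2 gives $\|D_0\|\le C\delta$. The linear part of $\tilde K_{k+1}$ is $\mathcal L^g(K_k,J(K_k))+\mathcal L^g(D_k,e(D_k))$. As long as $\|D_k\|$ is small, Lemmas 3 and 4 and (21) give
$$\|D_{k+1}\|\le\|\tilde K_{k+1}\|+\|K_{k+1}\|\le\tfrac18\|D_k\|+C_L\|D_k\|^2+C_L\delta2^{-k}.$$
For small $\delta$, induction yields $\|D_k\|\le C_L\delta2^{-k}$ for all $k$, with a larger $C_L$.

Modulo constants, the Gaussian field in (19) has the law of $\sum_k\zeta_k$. Since $\sum g=0$, the factor $e^{\langle g,\varphi\rangle-\frac12\langle g,\mathcal A_q^{-1}g\rangle}$ is the product of the densities defining the $E_k^g$.

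Apply Lemma 2, and then (13) repeatedly, to the numerator and denominator of the Gibbs expectation. The constants $\sum_yJ(K_k)_y$ cancel. The normalised expectation in (2) therefore equals
$$\exp\Big(\sum_{k<k_*}\sum_ye(D_k)_y\Big)\;\frac{E_{k_*}^g\,\Xi(\tilde K_{k_*})}{E_{k_*}^0\,\Xi(K_{k_*})}.$$

The exponent is at most $C_L\delta$ in absolute value. For any activity $K$ at scale $k_*$,
$$\sum_X\|K(X)\|\le|\Lambda|_{k_*}\|K\|\le C_L\|K\|.$$
By (5) and Lemma 1, both expectations in the ratio thus differ from $1$ by at most $C_L\delta$. Taking $\delta$ small in terms of $\varepsilon$ proves Theorem 2. ∎

## 4. Application to crystals

### 4.1 Removing the rotational degeneracy

For a $d\times d$ matrix $B$, put $s(B)=\frac12\big((\operatorname{tr}B)^2-\operatorname{tr}B^2\big)$. In dimension two, $s=\det$. Integration by parts gives $\int s(\nabla v)=0$ for periodic Lipschitz $v$. With the Frobenius norm, every matrix $F$ satisfies
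$$s(F-I)\ge\tfrac18|F-I|^2-C\operatorname{dist}(F,SO(d))^2. \tag{23}$$

To prove this, first let $B=R-I$ with $R\in SO(d)$. The nonzero eigenvalues of $B_{\rm sym}$ are negative and occur in equal pairs, so $(\operatorname{tr}B)^2\ge2|B_{\rm sym}|^2$. Also $\operatorname{tr}B^2=2|B_{\rm sym}|^2-|B|^2$. Hence $s(B)\ge\frac12|B|^2$. For general $F$, expand the quadratic form $s$ around $R-I$, where $R$ is a nearest rotation, and use Young's inequality.

### 4.2 The model of [HMR] satisfies (H1) and (H2)

**The constraints are local.** We show that (Ω3) follows from (Ω4). The map $\hat\omega-l\,\mathrm{id}$ is periodic, so $\hat\omega$ is proper of degree one. In particular it is onto.

Under (Ω4), all affine pieces have positive determinant. Thus every point outside the image of the edges has exactly one preimage. The map is also open: it is a local homeomorphism away from the vertices, and it winds a positive number of times around each vertex. Two points with the same image would therefore produce an open set of points with two preimages. Hence $\hat\omega$ is injective.

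**Variables at vacancies.** Identify $A_2$ with $\mathbb Z^2$ through the basis $(1,\tau)$. Let $\sigma_x=1$ at vacancies and $\sigma_x=0$ otherwise. Put $\hat u(x)=\hat\omega(x)-lx$ and
$$u(x)=\hat u(x)+\sigma_xv_x,$$
where the $v_x$ are independent of each other and of $\omega$, with density $(\beta/\pi)e^{-\beta|v|^2}$. Note that $\hat u$ is a local function of $(u,\sigma)$. It equals $u$ at occupied sites and the neighbour average of $u$ at vacancies.

**The local energy.** For a lattice triangle $\Delta$, let $F_\Delta=\nabla\hat\omega|_\Delta$ and
$$e_\Delta=\frac12\Big[\sum V(a_j)-3V(l)-\frac{3V'(l)}{2l}(\det F_\Delta-l^2)\Big]+c_*\det(F_\Delta-lI).$$
The sum runs over the sides with both endpoints occupied, and $a_j$ are their deformed lengths. By periodicity, both determinant terms sum to zero over the torus.

By (1) and (23), we can fix $c_*\in(0,1]$ so that
$$e_\Delta\ge c|F_\Delta-lI|^2$$
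for every allowed triangle without vacancies. If $\Delta$ has a vacant corner, then (Ω1) and (Ω2) bound the diameter of the surrounding hexagon. In that case $|F_\Delta|\le C$ and $e_\Delta\ge-C$.

Let $\Delta_x$ have corners $x,x+1,x+\tau$, and let $\Delta_x'$ have corners $x,x+\tau,x+\tau^2$. Put $m'=m-\beta^{-1}\log(\beta/\pi)\ge m-1$ and
$$U_x=e_{\Delta_x}+e_{\Delta_x'}+\frac17\sum_{|y-x|\le1}\sigma_y\big(m'+|u(y)-\hat u(y)|^2\big).$$
Set $U_x=\infty$ if (Ω1), (Ω2) or (Ω4) fails within distance $5$ of $x$. Then $U_x$ has the form $U(Du(x),\sigma^x)$ for a fixed range $r$, and the law of $(u,\sigma)$ has density proportional to $e^{-\beta\sum_xU_x}$.

The forward differences of $u$ satisfy
$$|\nabla u(x)|^2\le C\Big(|F_{\Delta_x}-lI|^2+\sum_{|y-x|\le1}\sigma_y|u(y)-\hat u(y)|^2\Big).$$
If no site within distance $1$ of $x$ is vacant, (H1) follows from the lower bound on $e_\Delta$. Otherwise $F_{\Delta_x}$ is bounded, and the term $m'/7$ absorbs all bounded contributions once $m\ge m_0(V,\alpha)$. So (H1) holds with $c_0$ independent of $m$ and $\beta$.

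The function $U(\cdot,0)$ does not depend on $m$ or $\beta$. Near $0$ the constraints are inactive, so it is $C^2$ there. It is nonnegative and vanishes at $0$, which gives (H2). Since the added terms sum to zero, $\mathcal A_0$ is the Hessian $\mathcal A$ of Section 1.

### 4.3 Proof of Theorem 1

Apply Theorem 2 with $n_0=2$ and a small error $\varepsilon'$, taking $O=\{0,x\}$ and $g=t(1_{\{x\}}-1_{\{0\}})$. Define the real symmetric matrix $G^q(x)$ by $\langle g,\mathcal A_q^{-1}g\rangle=t\cdot G^q(x)t$.

First choose $\chi(1)=e^{-t\cdot t/4}$. This exactly cancels the contribution of $v_0$ and $v_x$. Hence
$$\mathbb E\,e^{\sqrt\beta\,t\cdot\xi_x}=\exp\big(\tfrac12t\cdot G^q(x)t+R_0(t)\big), \tag{24}$$
where $R_0$ is holomorphic and $|R_0|\le2\varepsilon'$ for $|t|\le t_0$. We have $R_0(0)=0$, and $\nabla R_0(0)=0$ because $\mathbb E\xi_x=0$. The Schwarz lemma and Cauchy's estimates give
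$$|R_0(t)|\le C\varepsilon'|t|^2,\qquad\beta\,\mathbb E[\xi_x\xi_x^T]=G^q(x)+O(\varepsilon'). \tag{25}$$

Since $|q|\le\varepsilon'$, the operator $\mathcal A_q$ lies between $(1-C\varepsilon')\mathcal A$ and $(1+C\varepsilon')\mathcal A$. Also $G_N(x)\ge cI$, because $\mathcal A$ is bounded. This proves the first assertion of (a).

Next we find the large-distance behaviour of $G^q$. In Euclidean momentum coordinates,
$$G^q(x)=\frac2{N^2}\sum_{p\ne0}(1-\cos p\cdot x)\,\hat{\mathcal A}_q(p)^{-1}.$$
Write $\hat{\mathcal A}_q(p)=a_q(p)+O(|p|^3)$, where $a_q$ is homogeneous of degree two. Insert a smooth cutoff at $|p|\asymp1/|x|$.

The low momenta contribute $O(1)$, since $1-\cos p\cdot x\le|p|^2|x|^2$. The high-momentum part of $\hat{\mathcal A}_q^{-1}$ has gradient at most $C(|p|+|x|^{-1})^{-3}$, and the integral of this bound is $O(|x|)$. One summation by parts therefore bounds the cosine term by $O(1)$. Replacing the remaining sum by an integral costs $O(|x|/N)$. Since the unit cell of $A_2$ has area $\sqrt3/2$, we obtain
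$$G^q(x)=\Sigma_q\log|x|+O(1),\qquad\Sigma_q=\frac{\sqrt3}{4\pi^2}\int_0^{2\pi}a_q(e^{i\vartheta})^{-1}\,d\vartheta. \tag{26}$$

The Gibbs measure is invariant under $\omega(\cdot)\mapsto\tau^{-1}\omega(\tau\,\cdot)$, and $|\tau x|=|x|$. Apply (25) and (26) at the six points $\tau^jx$, rotate back, and average. This gives
$$G^q(x)=\kappa\log|x|\,I+O(1),\qquad\kappa=\tfrac12\operatorname{tr}\Sigma_q. \tag{27}$$

For $q=0$, the identity $\sum_{z\in\{1,\tau,\tau^2\}}(p\cdot z)^2zz^T=\frac38(|p|^2I+2pp^T)$ shows that $a_0(p)$ has eigenvalues
$$\tfrac38(3a_\parallel+a_\perp)|p|^2\quad\text{and}\quad\tfrac38(a_\parallel+3a_\perp)|p|^2.$$
Thus $\frac12\operatorname{tr}\Sigma_0=\kappa_0$, and $|\kappa-\kappa_0|\le C\varepsilon'$. Equations (24), (25) and (27) now prove (b) and the rest of (a).

Finally, choose $\chi(1)=0$ and $t=i\mathbf k/\sqrt\beta$ in (2). When both sites are occupied, $u(x)-u(0)=\xi_x$. So (2) and (27) give (c). Taking $\varepsilon'$ small in terms of $\varepsilon$ completes the proof. ∎

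### 4.4 Positional long-range order in higher dimensions

Fix a periodic triangulation of $\mathbb R^d$ with vertex set $\mathbb Z^d$ that subdivides the unit cubes. For $u:\Lambda\to\mathbb R^d$, let $F_T$ be the gradient, on the simplex $T$, of the affine interpolation of $x\mapsto x+u(x)$.

**Corollary 3.** Let $d\ge3$. Suppose that a measurable finite-range interaction $U$ satisfies (H2) and
$$U(Du(x),\sigma^x)\ge c\sum_{T\subset x+[0,1]^d}\operatorname{dist}(F_T,SO(d))^2+c\,1_{\{\sigma_x\ne0\}}.$$
Then, for all large $\beta$,
$$\sup_{N,x}\mathbb E|u(x)-u(0)|^2\le C/\beta.$$
Moreover, for each fixed $\mathbf k\in\mathbb R^d$,
$$\mathbb E\big[e^{i\mathbf k\cdot(u(x)-u(0))}1_{\{\sigma_0=\sigma_x=0\}}\big]\to1\qquad(\beta\to\infty),$$
uniformly in $N$ and $x\ne0$.

The interaction may be fully rotation invariant and may contain hard constraints. Defects may form clusters of any size, provided the displayed lower bound holds.

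*Proof.* Add $c_*\sum_T\operatorname{vol}(T)\,s(F_T-I)$ to the local energy, summing over the same simplices. The total energy is unchanged and (H2) still holds. For small $c_*$, (23) gives (H1).

In $d\ge3$,
$$|G^q(x)|\le CN^{-d}\sum_{p\ne0}|p|^{-2}\le C.$$
Theorem 2 with $\chi\equiv1$ and Cauchy's estimate give the first claim, as in (25). Theorem 2 with $\chi=1_{\{0\}}$ and $t=i\mathbf k/\sqrt\beta$ gives the second. ∎

## References

- [ABKM] S. Adams, S. Buchholz, R. Kotecký, S. Müller, *Cauchy–Born rule from microscopic models with non-convex potentials*, arXiv:1910.13564.
- [Au] S. Aumann, *Spontaneous breaking of rotational symmetry with arbitrary defects and a rigidity estimate*, arXiv:1408.5375.
- [Ba] R. Bauerschmidt, *A simple method for finite range decomposition of quadratic forms and Gaussian fields*, Probab. Theory Related Fields 157 (2013).
- [BCHMR] R. Bauerschmidt, D. Conache, M. Heydenreich, F. Merkl, S. Rolles, *Dislocation lines in three-dimensional solids at low temperature*, arXiv:1811.12812.
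- [BCS] S. Buchholz, C. Cotar, F. Schweiger, *Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field*, arXiv:2608.14526.
- [BPR] R. Bauerschmidt, J. Park, P.-F. Rodriguez, *The Discrete Gaussian model, I*, Ann. Probab. 52 (2024).
- [BY] D. Brydges, H.-T. Yau, *Grad φ perturbations of massless Gaussian fields*, Comm. Math. Phys. 129 (1990).
- [CDKM] S. Conti, G. Dolzmann, B. Kirchheim, S. Müller, *Sufficient conditions for the validity of the Cauchy–Born rule close to SO(n)*, J. Eur. Math. Soc. 8 (2006).
- [CS] J. Conlon, T. Spencer, *A strong central limit theorem for a class of random surfaces*, Comm. Math. Phys. 325 (2014).
- [FT] G. Friesecke, F. Theil, *Validity and failure of the Cauchy–Born hypothesis in a two-dimensional mass-spring lattice*, J. Nonlinear Sci. 12 (2002).
- [Ga] A. T. Gaál, *Long-range order in a hard disk model in statistical mechanics*, Electron. Commun. Probab. 19 (2014).
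- [GT] A. Giuliani, F. Theil, *Long range order in atomistic models for solids*, J. Eur. Math. Soc. 24 (2022).
- [Hi] S. Hilger, *Decay of covariance for gradient models with non-convex potential*, arXiv:2007.10869.
- [HMR] M. Heydenreich, F. Merkl, S. Rolles, *Spontaneous breaking of rotational symmetry in the presence of defects*, arXiv:1308.3959.
- [MR] F. Merkl, S. Rolles, *Spontaneous breaking of continuous rotational symmetry in two dimensions*, Electron. J. Probab. 14 (2009).
- [NH] D. R. Nelson, B. I. Halperin, *Dislocation-mediated melting in two dimensions*, Phys. Rev. B 19 (1979).
- [Ri] T. Richthammer, *Lower bound on the mean square displacement of particles in the hard disk model*, arXiv:1504.08147.
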